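\documentclass[11pt]{article}
\usepackage{amsmath, amssymb}

\title{Curvature and collapse for Calabi-Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\Z{\text{\bf Z}}
\def\Q{\text{\bf Q}}
\def\R{\text{\bf R}}
\def\C{\text{\bf C}}
\def\P{\text{\bf P}}
\def\arrow{\rightarrow}
\def\qed{\ QED }
\def\Aut{\text{Aut}}
\def\vol{\text{vol}}
\def\Rm{\text{Rm}}
\def\mult{\text{mult}}
\def\V{\mathcal{V}}
\def\M{\mathcal{M}}

\begin{document}
\maketitle

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}

Two finiteness problems dominate the geometry of Calabi-Yau manifolds. The Morrison-Kawamata cone conjecture concerns all the ample classes on one manifold. Yau's conjecture concerns all the manifolds of one dimension. In both problems, one has to control polarizations of arbitrarily large degree.

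Totaro proved the cone conjecture for klt pairs of dimension 2, by way of the Torelli theorem for K3 surfaces \cite{Totaro}. It has recently been established, under an additional assumption, for rationally connected pairs \cite{RC}. Polarizations of a fixed degree are finite up to automorphisms \cite{Serebrennikov}. As for Yau's conjecture, the fibered Calabi-Yau threefolds are bounded \cite{EFGMS}, and so are those with a given cubic form and second Chern class \cite{Li}.

Without a Torelli theorem, the natural source of compactness is the Ricci-flat metric, scaled to have volume 1. Dai and Liu showed that a bound on its diameter leaves only finitely many deformation types \cite{DL}. So we need to know what happens as the diameter goes to infinity. For a maximal degeneration, Gross-Wilson and Kontsevich-Soibelman predicted collapse along flat tori \cite{GW, KS}. Within one polarized family, the second Chern class bounds the curvature in $L^2$, and such a bound is also the starting point of Cheeger-Tian's theory in real dimension 4 \cite{CT}. But the two conjectures involve sequences with no bound on the degree.

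In this paper we bound the curvature with no assumption on the degree, the Chern classes or the topology. We assume only that the K\"ahler class is {\it thick}, an algebraic condition at a very general point. Then the set where the curvature exceeds $\lambda$ has measure at most $C/\lambda$ (Theorem \ref{curvature}). We deduce that, in every dimension, thick classes can only collapse along flat circles (Theorem \ref{flat}). In dimension 3 the hypothesis can be removed. Apart from finitely many families and their flops, every Ricci-flat K\"ahler metric on a simply connected Calabi-Yau threefold is collapsed along flat circles at nearly every point (Theorem \ref{threefold}). Finally, on a fixed manifold, the periods prevent these circles from spanning the tangent space (Theorem \ref{periods}).

These results fall short of proving either conjecture. In particular, we do not rule out collapse along a single circle.

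The idea of counting sections along the diagonal of $X\times X$ comes from recent work on abundance and on Picard numbers \cite{OpenAI}, \cite[section 12]{Xu}. We combine it with a form of Demailly's Morse inequalities \cite{Demailly}, the formula for equilibrium measures which goes back to Berman \cite{Berman}. The new step is to apply that formula both on the projectivized tangent bundle and on its fibers.

\section{The finiteness conjectures}
\label{conjectures}

In this section, we recall the two conjectures, define thick classes, and give some examples.

We work over the complex numbers. A {\it Calabi-Yau manifold }is a smooth projective variety $X$ of dimension $n\geq 2$ with trivial canonical bundle. A {\it fibration }is a surjective morphism with connected fibers to a normal projective variety of dimension strictly between $0$ and $n$. Write $N^1(X)$ for the real vector space of divisors modulo numerical equivalence.

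\begin{conjecture}
(1) (Morrison, Kawamata) The group $\Aut(X)$ has a rational polyhedral fundamental domain on the cone of nef effective classes in $N^1(X)$.

(2) (Yau) The simply connected Calabi-Yau threefolds form finitely many deformation classes.
\end{conjecture}

By Yau's theorem, each ample class $A$ in $N^1(X)$ contains a unique Ricci-flat K\"ahler form $\omega$. Let $\Rm$ be its curvature tensor, and let $\mu=\omega^n/A^n$, a probability measure on $X$.

Let $E$ be the exceptional divisor of the blow-up of $X$ at a very general point. The {\it width }$w(A)$ is the largest number $t$ such that $A-tE$ is pseudo-effective \cite{AI}. (We usually omit pullbacks from the notation.) The width is homogeneous of degree 1 and does not decrease when we add an ample class, and so it is continuous on the ample cone. Counting conditions shows that $A^n\leq w(A)^n$. For $c>0$, we say that $A$ is {\it $c$-thick }if
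$$A^n\geq c\, w(A)^n.$$
This condition is unchanged by scaling $A$.

Let $\epsilon$ be the Seshadri constant of $A$ at a very general point. Then $(A-w(A)E)(A-\epsilon E)^{n-1}\geq 0$, that is, $w(A)\epsilon^{n-1}\leq A^n$. So a lower bound for $\epsilon^n/A^n$ implies thickness.

{\bf Example. }Let $X$ be the $n$th power of the elliptic curve $\C/(\Z+\tau\Z)$, with the product principal polarization. The Seshadri constant is at least 1, and so these classes are $c$-thick with $c$ independent of $\tau$. As the imaginary part of $\tau$ grows, the metric collapses along flat circles. Thus thickness alone does not bound the diameter.

{\bf Example. }Let $H$ be an ample class on a K3 surface $S$, and give $S\times S$ the class $p_1^*H+tp_2^*H$, scaled to have volume 1. As $t\arrow 0$, the curvature tends to infinity almost everywhere, and at small scales the manifold looks like $\C^2\times S$. So Theorems \ref{curvature} and \ref{flat} would be false without thickness.

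\section{Curvature}

\begin{theorem}
\label{curvature}
For $n\geq 2$ and $c>0$, there is a constant $C$ with the following property. Let $A$ be a $c$-thick ample class with $A^n=1$ on a Calabi-Yau manifold of dimension $n$. Then the Ricci-flat metric in the class $A$ satisfies
$$\mu\{ x\in X: |\Rm(x)|>\lambda\}\leq C/\lambda$$
for all $\lambda>0$.
\end{theorem}

Let $P\arrow X$ be the bundle of tangent lines, and let $\xi$ be the class of $O(1)$ on $P$. Thus $P$ has dimension $N=2n-1$. Put $b=\binom{2n-1}{n}$. The first step is to find many twisted symmetric differentials on $X$.

\begin{lemma}
\label{diagonal}
Let $A$ be an ample $\Q$-divisor, $V=A^n$ and $w=w(A)$. Then there is a rational number $0<\tau\leq w$ such that
$$\vol_P(\tau\xi+2A)>\frac{bV^2}{2nw}.$$
\end{lemma}

{\bf Proof. }Let $Y$ be the blow-up of $X\times X$ along the diagonal. The exceptional divisor is $P$, and the class $L_t=p_1^*A+p_2^*A-tP$ restricts to $t\xi+2A$ on $P$. We have $\vol(L_0)=\binom{2n}{n}V^2=2bV^2$. For $t>w$, the class $L_t$ is not big, as we see by restricting it to a very general fiber of $p_1$.

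Where $L_t$ is big, its volume is a $C^1$ function of $t$. At a rational value of $t$, the derivative is $-2n$ times the restricted volume of $L_t$ on $P$ \cite[Corollary C]{BFJ}. The restricted volume is at most the volume of the restriction. Therefore
$$2bV^2\leq 2n\int_0^w \vol_P(t\xi+2A)\, dt.$$
The integrand is continuous, and the lemma follows. \qed

The metric $\omega$ induces a metric on $O(1)$ and splits the tangent bundle of $P$ into vertical and horizontal parts. At the point given by a unit vector $v$ in $T_xX$, the Chern form of $O(1)$ is
$$\sigma+h_v,\qquad h_v=-\frac{i}{2\pi}\langle R(\cdot,\cdot)v,v\rangle.$$
Here $\sigma$ is the vertical Fubini-Study form, $R$ is the curvature of $TX$, and $h_v$ is a horizontal $(1,1)$-form. By the symmetries of a K\"ahler curvature tensor, the trace of $h_v$ with respect to $\omega$ is a multiple of the Ricci curvature at $v$. So the trace is zero.

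Write $\|h_v\|$ for the largest absolute value of an eigenvalue of $h_v$. Write $\nu_x$ for the probability measure $\sigma^{n-1}$ on the fiber $P_x\cong\P^{n-1}$.

\begin{lemma}
\label{directions}
For each $\kappa>0$ there is a number $K=K(n,\kappa)$ such that, if $\|h_v\|\leq a$ on a subset of $P_x$ of measure at least $\kappa$, then $|\Rm(x)|\leq Ka$.
\end{lemma}

{\bf Proof. }Otherwise there are K\"ahler curvature tensors $R_j$ on $\C^n$ of norm 1, and sets $S_j\subset \P^{n-1}$ of measure at least $\kappa$, with $\|h_v\|\leq 1/j$ on $S_j$. We can assume that $R_j$ converges to a tensor $R$ of norm 1. For this tensor, $h_v$ vanishes on $\limsup S_j$, which has positive measure. Since $h_v$ is real analytic in $v$, it vanishes for all $v$. So $R=0$, a contradiction. \qed

We use two results of pluripotential theory. Let $\theta$ be a smooth closed $(1,1)$-form in a big class on a compact K\"ahler manifold of dimension $k$. For a $\theta$-plurisubharmonic function $u$, write $\theta_u^k$ for the non-pluripolar power of $\theta+dd^cu$.

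(a) Given a $\theta$-plurisubharmonic function $\varphi$, let $\psi$ be the regularized supremum of the $\theta$-plurisubharmonic functions $u\leq 0$ such that $u\leq \varphi+O(1)$. Then $\int\theta_{\psi}^k=\int\theta_{\varphi}^k$ and $\theta_{\psi}^k\leq 1_{\{\psi=0\}}\theta^k$ \cite[section 2 and Theorem 3.8]{DDL}.

(b) For any $\theta$-plurisubharmonic function $u\leq 0$, the measures $\theta_u^k$ and $\theta^k$ agree on the set $\{u=0\}$ \cite{DT}.

Also, in the situation of (b), the form $\theta$ is semipositive at every point where $u=0$. This follows from the sub-mean value inequality on small discs.

\medskip
{\bf Proof of Theorem \ref{curvature}. }We prove the scale-invariant statement that
$$\mu\{|\Rm|>\lambda\}\leq \frac{C}{\lambda w},$$
where $w=w(A)$. This suffices, since $w\geq 1$ when $A^n=1$. The Ricci-flat metric depends smoothly on $A$, and the width is continuous. So, after decreasing $c$ slightly, we can assume that $A$ is rational. Let $V=A^n$.

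Choose $\tau$ as in Lemma \ref{diagonal}. By Fujita approximation, there is a birational morphism $p:P'\arrow P$ from a smooth projective variety, with
$$p^*(\tau\xi+2A)\equiv M+F,\qquad M^N>\frac{bV^2}{2nw}.$$
Here $M$ is an ample $\Q$-divisor and $F$ is an effective $\Q$-divisor. Let $m$ be the degree of $M^{n-1}$ on a general fiber of $P'\arrow X$.

For $s\geq 0$, consider the smooth form
$$\theta_s=\tau(\sigma+h_v)+(2+s)\omega$$
on $P$. Choose a K\"ahler form $\omega_M$ in the class of $M$, and write $p_*(\omega_M+[F])=\theta_0+dd^c\varphi$. Then $\varphi$ is $\theta_s$-plurisubharmonic, and its non-pluripolar mass with respect to $\theta_s$ is $(M+sA)^N$. Let $\psi_s$ be the envelope of $\varphi$ with respect to $\theta_s$, as in (a). Let $D_s=\{\psi_s=0\}$, a closed subset of $P$. Define
$$f_s(x)=\frac{\tau^{n-1}}{m}\,\nu_x(D_s\cap P_x).$$

We first show that $f_s\leq 1$ almost everywhere. For each function $u$ in the definition of $\psi_s$, the current $p^*(\theta_s+dd^cu)-[F]$ is positive. The function $\psi_s$ is an $L^1$ limit of such functions, and so the same holds for $\psi_s$.

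Let $x$ be a general point of $X$. If $\psi_s$ is identically $-\infty$ on $P_x$, then $f_s(x)=0$. If not, we can restrict the current $p^*(\theta_s+dd^c\psi_s)-[F]$ to the fiber $P'_x$. The result is a positive current in the ample class $M|_{P'_x}$, and so its non-pluripolar mass is at most $m$. Hence $\psi_s|_{P_x}$ has mass at most $m$ with respect to $\tau\sigma$. By (b), the part of this mass on $D_s\cap P_x$ is $\tau^{n-1}\nu_x(D_s\cap P_x)$. Thus $f_s(x)\leq 1$.

Next we bound the average of $f_s$ from below. At each point of $D_s$, the form $\theta_s$ is semipositive, and so $(2+s)\omega+\tau h_v\geq 0$. Since $h_v$ has trace zero, it follows that
\begin{equation}
\label{small}
\|h_v\|\leq (n-1)(2+s)/\tau \quad\text{on } D_s.
\end{equation}
The inequality of arithmetic and geometric means also gives, on $D_s$,
$$\theta_s^N=b\,\tau^{n-1}\sigma^{n-1}\wedge((2+s)\omega+\tau h_v)^n\leq b\,\tau^{n-1}(2+s)^n\sigma^{n-1}\wedge\omega^n.$$
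Integrating and using (a), we get
\begin{equation}
\label{morse}
(M+sA)^N\leq b(2+s)^nVm\int_X f_s\, d\mu.
\end{equation}

We use (\ref{morse}) twice. For $s=0$, together with $f_0\leq 1$, it gives
$$m\geq \frac{V}{2^{n+1}nw}\geq \kappa w^{n-1},\qquad\text{where } \kappa=\frac{c}{2^{n+1}n}.$$
Since $m\leq \tau^{n-1}\leq w^{n-1}$, we conclude that
\begin{equation}
\label{size}
m/\tau^{n-1}\geq \kappa \quad\text{and}\quad \tau\geq \kappa^{1/(n-1)}w.
\end{equation}

Now let $s\geq 2$. Since $M$ and $A$ are nef, $(M+sA)^N$ is at least the single term $bs^nA^nM^{n-1}=bs^nVm$. So (\ref{morse}) gives
$$\int_X f_s\, d\mu\geq \Big(\frac{s}{s+2}\Big)^n\geq 1-\frac{2n}{s}.$$
Because $f_s\leq 1$, the set where $f_s<1/2$ has measure at most $4n/s$.

At every other point $x$, the set $D_s\cap P_x$ has measure at least $\kappa/2$, by (\ref{size}). By (\ref{small}), (\ref{size}) and Lemma \ref{directions}, we then have $|\Rm(x)|\leq C_1s/w$, where $C_1$ depends only on $n$ and $c$. Taking $s=\lambda w/C_1$ proves the statement with $C=4nC_1$. (If this value of $s$ is less than 2, the statement is trivial.) \qed

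\section{Flat limits}
\label{limits}

In this section, we describe a collapsing metric near almost every point, at the first scale where it stops looking like Euclidean space.

Let $d=2n$. For a point $x$ in a compact Ricci-flat $d$-manifold, let $\V(x,r)$ be the volume of the ball $B(x,r)$ divided by the volume of a Euclidean ball of the same radius. By Bishop-Gromov, this is a nonincreasing function of $r$. Fix $\delta=\delta(d)>0$ so small that $\V(x,r)\geq 1-\delta$ implies a lower bound, proportional to $r$, for the harmonic radius on $B(x,r/2)$ \cite{Anderson}. Let $r(x)$ be the largest number with $\V(x,r(x))=1-\delta$.

Let $\M$ be the space of pointed Gromov-Hausdorff limits $(Z,z)$ of complete pointed Ricci-flat $d$-manifolds with $\V(x,1)=1-\delta$. It is compact and metrizable, and we fix a metric on it. We use the following results of Cheeger-Colding \cite{CC} and Cheeger-Naber \cite{CN}.

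Volume measures converge in $\M$. Each $Z$ has a connected open regular part $Z_0$, which is a real analytic Ricci-flat manifold and on which the convergence is smooth. The space $Z$ is the completion of $Z_0$. Inside any fixed ball, the $\epsilon$-neighborhood of the singular set $Z-Z_0$ has volume $O(\epsilon^3)$.

We also use Vitali's covering lemma. Any family of balls of bounded radius has a disjoint subfamily such that every ball meets a chosen ball of at least half its radius. With Bishop-Gromov, this gives the maximal inequality: the set of centers of balls on which a function $f\geq 0$ has average greater than $K$ has measure at most $5^d K^{-1}\int f\, d\mu$.

Given a Calabi-Yau manifold with Ricci-flat metric $g$, send each point $x$ to the pointed space $(X,r(x)^{-2}g,x)$ in $\M$. The image of $\mu$ is a probability measure on $\M$, which we call the {\it local law }of the metric. (Limits of this kind were introduced for graphs by Benjamini and Schramm \cite{BS}.) Every sequence of local laws has a weakly convergent subsequence.

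\begin{theorem}
\label{flat}
Let $X_i$ be Calabi-Yau manifolds of dimension $n$, with $c$-thick ample classes $A_i$ such that $A_i^n=1$. Suppose that the diameters of the Ricci-flat metrics tend to infinity, and that the local laws converge to a measure $\pi$. Then $\sup_{X_i} r\arrow 0$. Moreover, $\pi$-almost every space is a flat orbifold $\C^n/\Gamma$, where $\Gamma$ is a discrete group of holomorphic isometries which contains a nonzero translation.
\end{theorem}

We first prove two lemmas on flat spaces.

\begin{lemma}
\label{orbifold}
Let $Z$ be a space in $\M$ whose regular part is flat. Then $Z=\R^d/\Gamma$ for a discrete group of isometries $\Gamma$, and the inverse image of $Z_0$ in $\R^d$ is connected.
\end{lemma}

{\bf Proof. }Call an orthonormal frame $e_1,\ldots,e_d$ at a point of $Z_0$ {\it good }if every geodesic starting in the plane of $e_1$ and $e_2$ stays in $Z_0$ for all time. We first show that almost every frame is good.

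Suppose that a frame is not good. Let $u$ be a shortest vector in that plane whose geodesic ends on the singular set, and suppose that $|u|\leq R$. The exponential map is 1-Lipschitz on the open disc of radius $|u|$. So there is a point $q$ of the grid $\epsilon\Z^2$ in this disc whose image lies within $2\epsilon$ of the singular set.

For each $q$, parallel translation along $q$ is an injective measure-preserving map on the part of the frame bundle where it is defined. There are $O(\epsilon^{-2})$ choices of $q$. So these frames, over a bounded subset of $Z$, have measure $O(\epsilon^{-2}\epsilon^3)$. Letting $\epsilon\arrow 0$ shows that almost every frame is good.

Choose a point $x$ at which almost every 2-plane is good, and identify $T_xZ$ with $\R^d$. The exponential map is a local isometry on an open set of full measure. Almost every pair of vectors spans a good plane, and then the segment between them maps to a geodesic in $Z_0$ of the same length. So the exponential map extends to a 1-Lipschitz map $e:\R^d\arrow Z$.

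Let $W=e^{-1}(Z_0)$. This open set is dense and connected, since it contains almost every segment. Near a point of $W$, in flat coordinates on $Z_0$, the map $e$ preserves the length of almost every segment, and hence of every segment. So $W\arrow Z_0$ is a local isometry. Paths lift, because $\R^d$ is complete and $e$ is continuous. Thus $W\arrow Z_0$ is a covering map.

Let $\Gamma$ be the group of isometries $\gamma$ of $\R^d$ with $e\gamma=e$. It is discrete, since $e$ is locally injective on $W$. Suppose that $e(p)=e(q)$ lies in $Z_0$. Then there is an isometry $\gamma$ with $\gamma(p)=q$ and $e\gamma=e$ near $p$. The set of points near which $e\gamma=e$ is open and closed in $W$, and so $\gamma$ is in $\Gamma$. Thus $Z_0=W/\Gamma$. Taking completions gives $Z=\R^d/\Gamma$. \qed

For $(Z,z)$ in $\M$ and $R>0$, let $\beta_R(Z,z)$ be the fraction of the volume of $B(z,R)$ occupied by the points $y$ with $\V(y,2)\leq 1-\delta$. By volume convergence, $\beta_R$ is upper semicontinuous on $\M$.

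\begin{lemma}
\label{translation}
If $Z=\R^d/\Gamma$ and $\Gamma$ contains no nonzero translation, then $\beta_R(Z,z)\arrow 0$ as $R\arrow\infty$.
\end{lemma}

{\bf Proof. }By Bieberbach's theory, $\Gamma$ preserves an affine subspace $E$ and acts cocompactly on it \cite[section 5.4]{Ratcliffe}. It acts on $\R^d=E\times E^{\perp}$ factor by factor, linearly on $E^{\perp}$.

Let $\Gamma_0$ be the kernel of the action on $E^{\perp}$. If $\Gamma_0$ were infinite, it would be an infinite subgroup of a crystallographic group on $E$, and so it would contain a translation. So $\Gamma_0$ is finite. Its fixed set in $E$ is a $\Gamma$-invariant affine subspace, hence all of $E$ by cocompactness. Thus $\Gamma_0=1$. In particular, $k=\dim E^{\perp}$ is positive.

Choose a compact set $K\subset E$ with $\Gamma K=E$. Let $y$ be a point of $Z$ with $\V(y,2)<1$, and lift it to $K\times E^{\perp}$. Some element $\gamma\neq 1$ moves the lift by at most 4. Only finitely many elements move a point of $K$ by at most 4, and each $\gamma\neq 1$ acts nontrivially on $E^{\perp}$. So the $E^{\perp}$-component of the lift lies at bounded distance from a finite union of proper subspaces.

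These points therefore fill volume $O(R^{k-1})$ in $B(z,R)$, whereas the whole ball has volume at least a constant times $R^k$. \qed

{\bf Proof of Theorem \ref{flat}. }Suppose that $X_i$ contains a ball of fixed radius and of volume bounded below. Apply Bishop-Gromov to an annulus containing this ball, centered at a point at distance $D$ from it. We find that $X_i$ has volume at least a constant times $D$. Since the volumes are fixed and the diameters tend to infinity, the numbers $\rho_i=\sup_{X_i}r$ tend to zero.

Let $S_i$ be the set where $|\Rm|>1/\rho_i$. By Theorem \ref{curvature}, $\mu(S_i)\leq C\rho_i$. Let $G_i$ be the set of points $x$ such that $S_i$ fills at most half of $B(x,r(x)/4)$. By the maximal inequality, $\mu(G_i)\arrow 1$. So each $(Z,z)$ in the support of $\pi$ is a limit of rescalings at points $x_i$ of $G_i$.

The rescaled curvature is at most $\rho_i$ on half of the ball of radius $1/4$ about $x_i$, and the metrics converge smoothly on a larger ball. So the curvature of $Z_0$ vanishes on a set of positive measure. Since $Z_0$ is connected and real analytic, it is flat.

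By Lemma \ref{orbifold}, $Z=\R^d/\Gamma$. A subsequence of the complex structures converges to a parallel complex structure on $Z_0$. It lifts to a constant $\Gamma$-invariant complex structure on $\R^d$.

It remains to find a translation. Fix $R>0$ and $\eta>0$. Let $Q_i$ be the set of points of $X_i$ whose rescaling has $\beta_R<\eta$. Apply Vitali's lemma to the balls $B(x,Rr(x)/5)$ for $x$ in $Q_i$. Each $x$ in $Q_i$ then lies in $B(x',Rr(x'))$ for some chosen center $x'$ with $r(x)\leq 2r(x')$. For this center,
$$\V(x,2r(x'))\leq \V(x,r(x))=1-\delta.$$
Since $x'$ is in $Q_i$, the points with this property fill less than a fraction $\eta$ of $B(x',Rr(x'))$. Therefore
$$\mu(Q_i)\leq \eta\sum_{x'}\mu(B(x',Rr(x')))\leq 5^d\eta.$$

The set $\{\beta_R<\eta\}$ is open in $\M$, and so $\pi\{\beta_R<\eta\}\leq 5^d\eta$ for every $R$. By Fatou's lemma, the set of spaces for which $\beta_R\arrow 0$ has measure at most $5^d\eta$. As $\eta$ is arbitrary, it has measure zero. Lemma \ref{translation} completes the proof. \qed

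Let $\M_0\subset\M$ be the set of flat orbifolds $\C^n/\Gamma$ such that $\Gamma$ contains a nonzero translation. Say that a Ricci-flat K\"ahler metric, scaled so that $A^n=1$, is {\it $\eta$-collapsed along flat circles }if $\sup r<\eta$ and its local law gives measure greater than $1-\eta$ to the $\eta$-neighborhood of $\M_0$.

\begin{corollary}
\label{finite}
Fix $n$, $c>0$ and $\eta>0$. Outside finitely many deformation classes of Calabi-Yau manifolds of dimension $n$, the Ricci-flat metric in every $c$-thick ample class is $\eta$-collapsed along flat circles.
\end{corollary}

{\bf Proof. }By Theorem \ref{flat}, the metrics in $c$-thick classes with $A^n=1$ which are not $\eta$-collapsed have bounded diameter. Dai and Liu showed that compact K\"ahler $n$-folds with Ricci curvature and volume bounded below, and diameter bounded above, lie in finitely many deformation classes \cite[Theorem 1.8]{DL}. \qed

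\section{Calabi-Yau threefolds}

\begin{theorem}
\label{threefold}
For each $\eta>0$, there are finitely many deformation classes of threefolds with the following property. Let $X$ be a simply connected Calabi-Yau threefold. Then either $X$ is connected by flops to a member of one of these classes, or every Ricci-flat K\"ahler metric on $X$ is $\eta$-collapsed along flat circles.
\end{theorem}

Thus Yau's conjecture up to flops would follow if, for some $\eta>0$, every such threefold without a birational fibration had a deformation of the same kind carrying one metric that is not $\eta$-collapsed.

Here $H^1(X,O)=H^2(X,O)=0$, and so every K\"ahler class is an ample class in $N^1(X)$. Call a divisor {\it movable }if its linear system is nonempty and has no fixed component. A movable divisor becomes nef after finitely many flops, which preserve smoothness \cite{Flops}. It is then semi-ample \cite{KMM}. So a nonzero movable divisor either is big, with volume at least 1, or defines a fibration on a flop of $X$.

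The next lemma adapts the gap argument of Ein-K\"uchle-Lazarsfeld, Hwang-Keum and Nakamaye \cite{EKL, HK, Nakamaye}.

\begin{lemma}
\label{thick}
Let $X$ be a simply connected Calabi-Yau threefold on which every nonzero movable divisor is big. Then every ample class on $X$ is $(1/27)$-thick.
\end{lemma}

{\bf Proof. }We can assume that $A$ is rational. Suppose that $A^3<a^3$ for a rational number $a<w(A)/3$. Let $x$ be a very general point.

For a rational number $0\leq t<w(A)$, a {\it divisor of level }$t$ is an effective $\Q$-divisor $\Q$-linearly equivalent to $A$ with multiplicity at least $t$ at $x$. Let $B_t$ be the intersection of the supports of these divisors. Let $e(t)$ be the dimension of $B_t$ at $x$, with $e(0)=0$. We use the differentiation lemma: if a subvariety through $x$ is contained in $B_t$, then every divisor of level $t+a$ has multiplicity at least $a$ along it \cite[Proposition 2.3]{EKL}, \cite[Lemma 1.3]{Nakamaye}.

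Since $e(0)\leq e(a)\leq e(2a)\leq e(3a)\leq 2$, there is a $t$ in $\{0,a,2a\}$ with $e(t)=e(t+a)$.

Suppose that this dimension is 0. Then no curve $C$ through $x$ lies in $B_{t+a}$, and so $A\cdot C\geq a\,\mult_xC$. Thus the Seshadri constant is at least $a$, and $A^3\geq a^3$, a contradiction.

Suppose that the dimension is 2. Let $S\subset B_t$ be a prime divisor through $x$. Then $A-aS$ is effective. Since $x$ is very general and $H^1(X,O)=0$, the divisor $S$ is movable. So $S$ is big, and $A^3\geq a^3\vol(S)\geq a^3$, a contradiction.

So the dimension is 1. Let $C\subset B_t$ be a curve through $x$. It is an irreducible component of $B_{t+a}$. Choose $k$ so that the linear system of members of $|kA|$ with multiplicity at least $k(t+a)$ at $x$ has base locus $B_{t+a}$. Its fixed part does not contain $C$. So two general members $M_1,M_2$ of its moving part satisfy
$$(ka)^2A\cdot C\leq A\cdot M_1\cdot M_2\leq k^2A^3.$$
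Hence $A\cdot C<a$.

Let $D$ be $1/k$ times the average of many general members of this system. Let $\ell\leq 2/a$ be the log canonical threshold of $D$ at the generic point of $C$. Near that point, the non-klt locus of $(X,\ell D)$ is exactly $C$. Kawamata's subadjunction theorem \cite[section 8.6]{Kollar} shows that the geometric genus $g$ of $C$ satisfies
$$2g-2\leq (K_X+\ell D)\cdot C<2.$$
Since $X$ is not uniruled and $x$ is very general, $g=1$.

The curve $C$ belongs to an irreducible family $T$ of curves of geometric genus 1 which covers $X$. We take $T$ inside the Chow variety. For a general member, the normal sheaf of the normalization has degree zero and is generically generated by sections, and so it is trivial. Thus $T$ is a surface, and the universal family $U\arrow X$ is generically finite.

If this map had degree at least 2, then another member $C'$ would pass through a general point $y$ of $C$. Every divisor of level $t+a$ has multiplicity at least $a>A\cdot C'$ at $y$, and so it would contain $C'$. But a general point of $C$ lies on no other component of $B_{t+a}$. So $U\arrow X$ is birational.

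Replace $U$ and $T$ by smooth projective models. The divisor $K_U$ is a positive combination of all the exceptional divisors over $X$, and it has degree zero on a general fiber of $U\arrow T$. So a general fiber misses these divisors. Pull back a very ample divisor from $T$ and push it forward to $X$. The result is a nonzero movable divisor of degree zero on a covering family of curves. It is not big, a contradiction. \qed

{\bf Proof of Theorem \ref{threefold}. }If some nonzero movable divisor on $X$ is not big, then $X$ is connected by flops to a smooth simply connected Calabi-Yau threefold with a fibration. Engel, Filipazzi, Greer, Mauri and Svaldi showed that such threefolds form a bounded family \cite{EFGMS}. Otherwise, every K\"ahler class on $X$ is $(1/27)$-thick by Lemma \ref{thick}, and Corollary \ref{finite} applies. \qed

\section{Periods}

For the cone conjecture, the manifold is fixed and only the ample class varies. The fixed Hodge structure restricts the possible limits. In particular, it excludes collapse along the half-dimensional special Lagrangian tori which appear in maximal degenerations. For K3 surfaces, Fu and Ouyang use a similar argument with small cycles, building on work of Ouyang and Tian \cite{FO}.

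\begin{theorem}
\label{periods}
In the situation of Theorem \ref{flat}, suppose that all the manifolds $X_i$ are isomorphic to one manifold $X$. Then, for $\pi$-almost every limit $\C^n/\Gamma$, the translations in $\Gamma$ span a complex subspace which is neither $0$ nor $\C^n$.
\end{theorem}

{\bf Proof. }Let $\Omega$ be a holomorphic volume form on $X$. Let $T$ be the smallest rational Hodge substructure of $H^n(X,\Q)$ whose complexification contains $\Omega$. Cup product with a divisor kills $\Omega$, and hence kills $T$. So $T$ is primitive for every ample class.

The $L^2$ norm of a primitive harmonic $n$-form is determined by the cup product and the Hodge decomposition. Choose integral classes $c_1,\ldots,c_k$ which span $T$, and let $h_{ij}$ be the harmonic representative of $c_j$ for the $i$th metric. It follows that $\int\sum_j|h_{ij}|^2d\mu$ is independent of $i$. The form $\Omega$ is parallel, and its pointwise norm is also independent of $i$.

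Let $G_i(K)$ be the set of points $x$ such that $\sum_j|h_{ij}|^2$ has average at most $K$ on every ball centered at $x$. By the maximal inequality, its complement has measure $O(1/K)$. So $\pi$-almost every $Z=\C^n/\Gamma$ is a subsequential limit of rescalings at points $x_i\in G_i(K)$, for some $K$. Let $r_i=r(x_i)$. We can assume that $r_i^{-n}\Omega$ converges on $Z_0$ to a nonzero constant $(n,0)$-form $\Omega_Z$.

Suppose that $\Gamma$ contains $n$ translations which are linearly independent over $\C$. They define a map from a real $n$-torus to $Z$ on which $\Omega_Z$ has nonzero integral. By Poincar\'e duality for orbifolds, there is a class $e$ in $H^n_c(Z,\Z)$ with $\int_Z\Omega_Z\wedge e\neq 0$.

We can write $e=u^*[\alpha]$ as follows. Let $O$ be an open subset of a Euclidean space which is homotopy equivalent to a sufficiently high finite skeleton of $K(\Z,n)$. Let $\alpha$ be a closed $n$-form on $O$ representing the universal integral class. Then take for $u:Z\arrow O$ a classifying map which is smooth in the orbifold sense and constant outside a compact set.

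Lift $u$ to smooth maps $u_i:X\arrow O$ converging uniformly to $u$. We can take them to be uniformly Lipschitz for the rescaled metrics, and constant outside a ball of fixed rescaled radius about $x_i$. The forms $u_i^*\alpha$ are then uniformly bounded. They converge weakly to $u^*\alpha$ on $Z_0$, by the weak continuity of Jacobian minors. Small neighborhoods of the singular set have small volume, and so
$$r_i^{-n}\int_X\Omega\wedge u_i^*\alpha\arrow\int_Z\Omega_Z\wedge e\neq 0.$$

On the other hand, rescaling multiplies the pointwise norm of an $n$-form by $r_i^n$. Since $x_i$ is in $G_i(K)$, we have
$$\int_X h_{ij}\wedge u_i^*\alpha=O(r_i^n).$$
These integrals are integers, and $r_i\arrow 0$. So they vanish for all $j$ when $i$ is large. The class of $\Omega$ is a linear combination of the classes $c_j$, and therefore $\int_X\Omega\wedge u_i^*\alpha=0$, a contradiction.

Thus the translations do not span $\C^n$. Their span is nonzero by Theorem \ref{flat}. \qed

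When the translations span a proper subspace, the form $\Omega_Z$ can be exact. A cycle with nonzero period would then have to close up at a larger scale, and Theorem \ref{curvature} does not give enough regularity there to construct one. That is the case we leave open.

\end{document}
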